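\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\frb}{{\mathfrak b}}
\newcommand{\blam}{{\boldsymbol\lambda}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\title[Real Schubert calculus on three-step flag manifolds]{Real Schubert calculus on\\
two-step and three-step flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
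Vakil proved that every Schubert problem on a Grassmannian has an instance with only real
solutions, and he conjectured an extension to flag manifolds.
We prove this reality statement for all flag manifolds with at most three steps.
The Schubert conditions are arbitrary, and one choice of real flags serves for all problems.
We construct a solution over a field of Laurent series from each Knutson--Buch puzzle, by
deforming a complex of representations of the $2\times4$ commutative ladder one puzzle piece
at a time.
\end{abstract}
\maketitle

Four general real lines in space have two common transversals, which may be real or complex
conjugate.
Suppose that the first two lines meet.
Then one transversal passes through their common point and the other lies in their common
plane.
Each is found by linear algebra, so both are real, and they stay real when the first two lines
are moved slightly apart.
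To repeat this argument for a larger problem, one needs a name for each solution and a way to
follow the solution with that name out of a degenerate position.

We do this for flag manifolds with at most three steps, using puzzles as the names.
Our main result, Theorem~\ref{T:real}, is that for any $n$ and $r$ there are $r$ real flags in
$\C^n$ for which every Schubert problem with $r$ conditions, on every such flag manifold, is
transverse and has only real solutions.

Fulton asked how many solutions of an enumerative problem can be real, and Fulton and Pragacz
posed the question for flag manifolds~\cite[\S~9.8]{FP}.
Vakil answered it for Grassmannians~\cite{Va2}, using his geometric Littlewood--Richardson
rule~\cite{Va1}.
He conjectured a rule for flag manifolds which would show that there too all solutions can be
real, and the verified cases gave this for $n\leq5$.
Mukhin, Tarasov, and Varchenko later proved that real osculating flags work for
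Grassmannians~\cite{MTV}.
On other flag manifolds, Sottile treated conditions of codimension one~\cite{So}.
The monotone conjecture~\cite{RSSS} concerns conditions pulled back from Grassmannians, and was
proved for flags with dimensions $n{-}2$ and $n{-}1$ in~\cite{EGSV}.
For two steps, Knutson and Vakil conjectured a geometric meaning for partially filled
puzzles~\cite{CV}, and Coskun proved a different degeneration rule~\cite{Co}.
We know of no earlier reality theorem for arbitrary conditions and arbitrary $n$ with two or
three steps.
We do not settle the question for four or more steps.

Proofs by degeneration usually identify all components of each limit and show that they are
reduced.
We bypass this.
The number of solutions is already known from the puzzle rules of~\cite{KTW,BKPT,KZ}, so it is
enough to construct that many.
We lift a flag to a complex that has one diagonal block for each edge of a path across the
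puzzle.
The blocks off the diagonal are auxiliary variables, subject to the bilinear equations
$\partial^2=0$.
These complexes belong to a derived category of Dynkin type $\mathsf E_8$, which forces the
obstructions to the required deformations to vanish.
Orders of vanishing of determinants then show that different puzzles give different solutions.

Several ingredients come from earlier work.
Hein and Sottile~\cite{HS} replaced Schubert conditions by bilinear equations in auxiliary
variables, though their variables are not the ones used here.
Separating two flags by one simple reflection at a time, and the induction on the number of
flags, are due to Vakil.
Knutson~\cite{Kn} attached varieties to paths across Grassmannian puzzles.
Knutson and Zinn-Justin~\cite{KZ} recognized the puzzle labels as minuscule weights, and
Lemma~\ref{L:classes} is a version of their calculation.

Section~\ref{S:background} recalls Schubert problems and puzzles and assigns a complex to each
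puzzle label.
In Section~\ref{S:lifts} we assemble these complexes along a path and deform the result as the
path sweeps across a puzzle.
In Section~\ref{S:real} we show that the solutions obtained are distinct and deduce the reality
theorem.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Schubert problems, puzzles, and ladders}\label{S:background}

Fix a field $k$.
For the reality theorem, $k=\R$.

\subsection{Schubert problems}
Let $1\leq d\leq3$ and $0<n_0<\dotsb<n_d=n$.
The \emph{$d$-step flag manifold} with these dimensions consists of the flags
$E\colon E_0\subset\dotsb\subset E_d=k^n$ with $\dim E_c=n_c$.
For $d<c\leq3$, put $E_c:=k^n$ and $n_c:=n$.
We index complete flags by codimension, $F\colon k^n=F^0\supset F^1\supset\dotsb\supset F^n=0$.
The \emph{standard flag} $M$ has $M^i=\langle e_{i+1},\dotsc,e_n\rangle$.
It is preserved by the algebra $\frb$ of lower triangular matrices.

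A \emph{Schubert condition} is a word $\lambda\in\{0,\dotsc,d\}^n$ with
$\#\{i\mid\lambda_i\leq c\}=n_c$ for all $c$.
Its \emph{Schubert cell} is
\[
  X^\circ_\lambda F\ :=\ \{E\mid E_c\cap F^{i-1}\not\subset F^i
     \text{ if and only if }\lambda_i\leq c\}\,.
\]
Its codimension $|\lambda|$ is the number of inversions of $\lambda$, and its closure is the
\emph{Schubert variety} $X_\lambda F$.
A \emph{Schubert problem} is a list $\blam=(\lambda^1,\dotsc,\lambda^r)$ of conditions whose
codimensions add up to the dimension of the flag manifold.
For general complex flags $F_1,\dotsc,F_r$, the intersection
\begin{equation}\label{Eq:instance}
   X_{\lambda^1}F_1\ \cap\ \dotsb\ \cap\ X_{\lambda^r}F_r
\end{equation}
is transverse~\cite{Kl}.
Its cardinality $\deg\blam$ is the degree of the product of the classes $[X_{\lambda^i}]$.

\subsection{Puzzles}
There are 27 \emph{labels}.
Twenty-three are the fully parenthesized, strictly decreasing, nonempty words in the
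\emph{digits} $0,1,2,3$, such as $2$, $31$, $(21)0$, and $(32)(10)$.
The remaining four, which are due to Buch, are
\begin{equation}\label{Eq:Buch}
   3(((32)1)0)\,,\qquad (3(2(10)))0\,,\qquad (3(21))(10)\,,\qquad (32)((21)0)\,.
\end{equation}
Every label other than a digit is a concatenation $xy$ of two labels.

The edges of the triangular lattice are \emph{rising} ($/$), \emph{falling} ($\backslash$), or
\emph{horizontal}.
Describe a labelled unit triangle, pointing up or down, by the triple $(x,y,w)$ of labels on its
rising, falling, and horizontal edges.
The \emph{pieces} are the triangles $(c,c,c)$ for a digit $c$, and the triangles
\[
   (x,y,xy)\,,\qquad (y,xy,x)\,,\qquad (xy,x,y)
\]
for a label $xy$.
A \emph{puzzle} is a labelling of the unit edges of an upward triangle of side $n$ in which
every unit triangle is a piece and every boundary edge carries a digit.
Its \emph{boundary} $(\lambda,\mu,\nu)$ lists the words on its left, right, and bottom sides,
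each read from left to right.

We use the following theorem.
It is due to Knutson, Tao, and Woodward~\cite{KTW} for $d=1$, to Buch, Kresch, Purbhoo, and
Tamvakis~\cite{BKPT} for $d=2$, and to Knutson and Zinn-Justin~\cite{KZ} for $d=3$.

\begin{theorem}\label{T:puzzle}
 On a $d$-step flag manifold with $d\leq3$, we have
 $[X_\lambda][X_\mu]=\sum_\nu c^\nu_{\lambda,\mu}[X_\nu]$, where $c^\nu_{\lambda,\mu}$ is the
 number of puzzles with boundary $(\lambda,\mu,\nu)$ whose labels use the digits $0,\dotsc,d$.
\end{theorem}

\subsection{Ladders}
Let $R$ be a commutative $k$-algebra.
A \emph{level complex} over $R$ is a cochain complex $A$ of free $R$-modules with a finite
homogeneous basis, where each basis vector has a \emph{level} in $\{0,1,2,3\}$ and the
differential does not raise levels.
Maps of level complexes are also required not to raise levels.
The maps of all degrees from $A$ to $A'$ form a complex, with cohomology $\Hom^i(A,A')$.
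Let $A_c$ be the quotient of $A$ by the basis vectors of level less than $c$.
There are surjections $A=A_0\to A_1\to A_2\to A_3$, and we call $A_3$ the \emph{top} of $A$.

Let $P_0$ have a single basis vector, of level 3 and degree 0.
For $c>0$, let $P_c$ have a second basis vector, of level $c{-}1$ and degree 1, which is the
differential of the first.
The complex of maps from $P_c$ to $A$ is the cone of the inclusion of $\ker(A\to A_c)$ in $A$.
Thus, over $k$,
\begin{equation}\label{Eq:P}
   \Hom^i(P_c,A)=H^i(A_c)\,,\qquad
   \Hom^i(P_a,P_b)=\begin{cases}k&\text{if $i=0$ and $a\geq b$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
The $P_c$ generate the homotopy category of level complexes over a field.
In particular, $A$ is contractible when every $A_c$ is acyclic.
The classes $p_c:=[P_c]$ are a basis of the Grothendieck group $\Z^4$.
The Euler form $\langle p_a,p_b\rangle$ is $1$ if $a\geq b$ and is $0$ otherwise.

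A \emph{ladder} is a chain map $\varphi\colon A\to B$ of level complexes.
We identify it with its cone $N=A[1]\oplus B$, which is a level complex with the distinguished
subcomplex $B$.
A map of ladders is a map of level complexes $N\to N'$ that sends $B$ into $B'$.
We again write $\Hom^i$ for the cohomology of the complex of maps, and we write $|N|$ for the
level complex $N$ with its subcomplex forgotten.
Let $\calT$ be the homotopy category of ladders over $k$.
The \emph{class} of a ladder is $([A],[B])\in\Z^4\oplus\Z^4$, and the Euler form of $\calT$ is
\begin{equation}\label{Eq:chi}
  \chi\bigl((\alpha,\beta),(\alpha',\beta')\bigr)\ =\
   \langle\alpha,\alpha'\rangle+\langle\beta,\beta'\rangle-\langle\alpha,\beta'\rangle\,.
\end{equation}

A basis vector of a ladder lies in $A$ or in $B$ and has one of four levels.
These eight types are the indecomposable projective modules of the incidence algebra
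$k\mathsf A_2\otimes k\mathsf A_4$ of the $2\times4$ rectangle, and $\calT$ is the bounded
derived category of that algebra.
In particular, a ladder over $k$ is isomorphic to the direct sum of a contractible ladder and a
\emph{minimal} one, whose differential has no entries between basis vectors of the same type.
Homotopy equivalent minimal ladders are isomorphic.

The algebra $k\mathsf A_2\otimes k\mathsf A_4$ is derived equivalent to the path algebra of a
quiver of type $\mathsf E_8$; see~\cite[Introduction and \S~1.2]{La}.
The derived category of a Dynkin quiver is described in~\cite[\S~I.5]{Ha}.
Each indecomposable object is a shift of a module, and some power of the Auslander--Reiten
translation, which is an autoequivalence, carries it to a projective module.
With Gabriel's theorem, this gives the following facts about indecomposable objects $X,Y,Y'$ of
$\calT$.
\begin{enumerate}
 \item[(T1)] $X$ is \emph{exceptional}: $\Hom^*(X,X)=k$.
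   Taking classes is a bijection from indecomposables, up to even shifts, to the \emph{roots},
   which are the vectors $v$ with $\chi(v,v)=1$.
 \item[(T2)] $\Hom^i(X,Y)$ is nonzero for at most one $i$.
 \item[(T3)] If $\Hom^0(X,Y)$ and $\Hom^0(X,Y')$ are nonzero, then $\Hom^2(Y,Y')=0$.
\end{enumerate}
To see (T2) and (T3), take $X$ to be a projective module.
In (T3), $Y$ and $Y'$ are then modules over a hereditary algebra.

\subsection{Ladders for puzzle labels}
Write $x^+$, $x^-$, and $x^0$ for the label $x$ on a rising, falling, and horizontal edge.
For a digit $c$, the same symbols denote the ladders
\[
   c^+\ :=\ (P_c\to0)\,,\qquad c^-\ :=\ (0\to P_c)\,,\qquad
   c^0\ :=\ (P_c\xrightarrow{\ 1\ }P_c)\,.
\]
By~\eqref{Eq:P}, for any ladder $N=(A\to B)$ we have
\begin{equation}\label{Eq:digits}
 \begin{aligned}
  \Hom^i(c^0,N)&=H^i(A_c)\,,&\qquad \Hom^i(c^-,N)&=H^i(B_c)\,,\\
  \Hom^i(c^+,N)&=H^{i-1}(N_c)\,,&\qquad \Hom^i(N,c^-)&=\Hom^i(|N|,P_c)\,.
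 \end{aligned}
\end{equation}
In particular, $c^+$, $c^-$, and $c^0$ are exceptional.

For the other labels, we first define classes.
The map $\rho(\alpha,\beta):=(\beta,\beta-\alpha)$ preserves $\chi$ and satisfies $\rho^3=-1$.
Put
\[
  [c^0]:=(p_c,p_c)\,,\qquad [x^{\pm}]:=\rho^{\pm1}[x^0]\,,\qquad [(xy)^0]:=[x^+]+[y^-]\,.
\]
Write $[x^0]=(\alpha_x,\beta_x)$ and $\gamma_x:=\beta_x-\alpha_x$.
Then $[x^+]=(\beta_x,\gamma_x)$ and $[x^-]=(-\gamma_x,\alpha_x)$.
The recursion gives the following table, in which $c>b>a$.
\[
 \begin{array}{l|l|l}
   x&\alpha_x&\beta_x\\\hline
   a&p_a&p_a\\
   ba&p_b&p_a\\
   c(ba)&p_c+p_b-p_a&p_b\\
   (cb)a&p_b&p_a+p_b-p_c\\
   3(2(10))&p_3+p_2-p_0&p_2+p_1-p_0\\
   3((21)0)&p_3+p_2-p_0&p_1\\
   (32)(10)&p_2+p_1-p_0&p_1+p_2-p_3\\
   (3(21))0&p_2&p_0+p_1-p_3\\
   ((32)1)0&p_1+p_2-p_3&p_0+p_1-p_3\\
   3(((32)1)0)&p_3+p_2-p_0&p_1+p_2-p_3\\
   (3(2(10)))0&p_2+p_1-p_0&p_0+p_1-p_3\\
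   (3(21))(10)&p_2+p_1-p_0&2p_1-p_3\\
   (32)((21)0)&2p_2-p_0&p_1+p_2-p_3
 \end{array}
\]
Distinct labels have distinct classes, and the coefficients of each $\alpha_x$ and each
$\beta_x$ add up to 1.

\begin{lemma}\label{L:classes}
 The classes $[x^+]$, $[x^-]$, and $[x^0]$ are roots.
 If $(x,y,w)$ is a piece, then
 \begin{equation}\label{Eq:good}
    [x^+]+[y^-]=[w^0]\,,\qquad \chi([y^-],[x^+])=0\,,\qquad \chi([x^+],[y^-])=-1\,.
 \end{equation}
\end{lemma}

\begin{proof}
 For $(c,c,c)$ this is immediate from~\eqref{Eq:chi}.
 For $(x,y,xy)$ the first equation is a definition, and~\eqref{Eq:chi} gives
 \[
   \chi([y^-],[x^+])=\langle\beta_y,\gamma_x\rangle-\langle\gamma_y,\beta_x\rangle\,,\qquad
   \chi([x^+],[y^-])=-\langle\alpha_x,\alpha_y\rangle-\langle\beta_x,\gamma_y\rangle\,.
 \]
 Suppose that every digit of $x$ exceeds every digit of $y$.
 Then the first two brackets vanish, and the last two are products of sums of coefficients.
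 The four brackets are thus $0,0,1,0$.
 By the table, they have the same values for the first three labels in~\eqref{Eq:Buch}, and they
 are $-1,-1,1,0$ for the fourth.
 This proves~\eqref{Eq:good} for $(x,y,xy)$.
 It follows that $[(xy)^0]$ is a root when $[x^0]$ and $[y^0]$ are, so all the classes are roots.

 Finally, suppose that~\eqref{Eq:good} holds for $(x,y,w)$, and let
 $(v_1,v_2,v_3)=([x^+],[y^-],[w^0])$.
 The corresponding classes for $(y,w,x)$ are the images under $\rho^{-1}$ of $(-v_2,v_3,v_1)$.
 As $-v_2+v_3=v_1$, $\chi(v_3,-v_2)=0$, and $\chi(-v_2,v_3)=-1$, the equations~\eqref{Eq:good}
 hold for $(y,w,x)$.
\end{proof}

\begin{definition}
 A \emph{model} of $x^+$, $x^-$, or $x^0$ is a ladder over $k$ that is indecomposable in $\calT$,
 has the corresponding class, and whose top $A_3\to B_3$ lies in degree 0 and equals
 $k\to0$, $0\to k$, or $k\xrightarrow{1}k$, respectively.
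\end{definition}

\begin{lemma}\label{L:models}
 Each of $x^+$, $x^-$, and $x^0$ has a model, unique up to homotopy equivalence.
 \begin{enumerate}
  \item If $X$ and $Y$ are models, then $\Hom^2(X,Y)=0$, except possibly when one is rising and
     the other is falling.
  \item Let $(x,y,w)$ be a piece, $f$ a model of $x^+$, and $m$ a model of $y^-$.
     Then $\Hom^*(m,f)=0$, and $\Hom^i(f,m)=0$ for $i\neq1$.
     There is a cocycle $\theta\colon f\to m$ of degree $1$ such that $f\oplus m$, with the
     differential $\partial_f+\partial_m+\theta$, is a model of $w^0$.
 \end{enumerate}
\end{lemma}

\begin{example}
 The piece $(1,0,10)$ gives the model $P_1\to P_0$ of $(10)^0$, where the map is nonzero.
 Here every $A_c$ and $B_c$ has cohomology only in degree 0.
 For a model of $(2(10))^0$, however, the Euler characteristic of $A_0$ is
 $\langle p_0,p_2+p_1-p_0\rangle=-1$.
 This is why we work with complexes instead of subspaces.\hfill$\diamond$
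\end{example}

\begin{proof}[Proof of Lemma~\ref{L:models}]
 By (T1) and Lemma~\ref{L:classes}, there is a minimal indecomposable ladder $N=(A\to B)$ with
 the given class.
 Minimality implies that $A_3$ and $B_3$ have zero differential.
 Apply (T2) and~\eqref{Eq:digits} with the digit 3.
 Each of $A_3$ and $B_3$ is concentrated in one degree, so it is zero or a line in an even degree,
 according as its Euler characteristic is 0 or 1.
 In the horizontal case $N_3$ has Euler characteristic 0, so (T2) shows that it is acyclic, and
 $A_3\to B_3$ is an isomorphism.
 An even shift and a rescaling of the basis give a model.
 The top determines the shift, so uniqueness follows from (T1).

 If neither $X$ nor $Y$ is falling, then both receive a nonzero map of degree 0 from $3^0$.
 If neither is rising, both receive one from $3^-$.
 Thus (1) follows from (T3).

 For (2), Lemma~\ref{L:classes} and (T2) show that $\Hom^*(m,f)=0$ and that $\Hom^*(f,m)$ is
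 spanned by one cocycle $\theta$, of some odd degree $j$.
 Put $m':=m[j{-}1]$, and let $N$ be $f\oplus m'$ with $\theta$ added to its differential.
 There is an exact triangle $m'\to N\to f$.
 Applying $\Hom^*(-,m')$ gives $\Hom^*(N,m')=0$, and applying $\Hom^*(-,f)$ gives
 $\Hom^*(N,f)=k$.
 Hence $\Hom^*(N,N)=k$, and $N$ is indecomposable with class $[w^0]$.
 As above, its top is an isomorphism.
 This forces $j=1$, and we may scale $\theta$ so that this isomorphism is 1.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Constructing solutions from puzzles}\label{S:lifts}

We sweep a path from the bottom of a puzzle to its two upper sides.
Each path has a matrix $g$, which does not depend on the labels.
The flags $gM$ and $M$ coincide at the start and are in general position at the end.
We will carry a solution along this sweep.
Throughout the section, $K$ is a field containing $k$.

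\subsection{Paths and their matrices}
A \emph{path} runs along unit edges from the lower left corner of the triangle to the lower right
corner, always moving to the right.
Begin with the bottom side and push it across one unit triangle at a time, treating the rows from
bottom to top.
Let $\Delta_1,\nabla_1,\Delta_2,\dotsc,\nabla_{q-1},\Delta_q$ be the upward and downward triangles
of a row, from left to right.
We cross them in the order
\[
   \Delta_q,\quad \Delta_{q-1},\ \nabla_{q-1},\quad \Delta_{q-2},\ \nabla_{q-2},\quad
   \dotsc,\quad \Delta_1,\ \nabla_1\,.
\]
Only the paths in this sequence will be used.
Crossing an upward triangle replaces a horizontal edge by a rising edge followed by a falling
edge.
Crossing a downward triangle replaces a falling edge $m$ followed by a rising edge $f$ by a
horizontal edge.
Just before such a crossing, the path is
\begin{equation}\label{Eq:path}
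  \underbrace{\text{rising}}_{\text{on the left side}},\quad
  \text{horizontal},\quad f',\ m,\ f,\quad\text{horizontal},\quad
  \underbrace{\text{falling}}_{\text{on the right side}},
\end{equation}
where $f'$ and $m$ are the rising and falling edges of one upward triangle, and each word stands
for a possibly empty run of edges.

A path $\pi$ has $n$ edges that are not falling, which index the columns of an $n\times n$ matrix
from left to right.
Its $n$ edges that are not rising likewise index the rows.
A horizontal edge indexes both a row and a column, and thus an entry.
Let $\calH_\pi$ be the space of matrices whose $(j,i)$ entry vanishes whenever the edge of column
$i$ is strictly to the right of the edge of row $j$.
It is stable under left and right multiplication by $\frb$.
If $(j,i)$ is the entry of a horizontal edge, then
\begin{equation}\label{Eq:corner}
   (uhv)_{ji}\ =\ u_{jj}\,h_{ji}\,v_{ii}\qquad\text{for }u,v\in\frb\text{ and }h\in\calH_\pi\,.
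\end{equation}
For the first path $\calH_\pi=\frb$, and for the last it consists of all matrices.
Crossing an upward triangle does not change $\calH_\pi$.
Crossing a downward triangle adjoins the matrix unit $e_{ji}$ of the new horizontal edge.

We define a field $K_\pi$ and an invertible matrix $g_\pi\in\calH_\pi$ over $K_\pi$.
For the first path they are $K$ and the identity matrix.
They do not change when we cross an upward triangle.
If $\pi'$ is obtained from $\pi$ by crossing a downward triangle, take a new variable $t$ and set
\begin{equation}\label{Eq:g}
   K_{\pi'}\ :=\ K_\pi((t))\,,\qquad
   g_{\pi'}\ :=\ (g_\pi+te_{ji})\cdot\operatorname{diag}(1,\dotsc,t^{-1},\dotsc,1)\,,
\end{equation}
with $t^{-1}$ in position $i$.
The entry of $g_\pi$ at each horizontal edge is 1.

\begin{lemma}\label{L:open}
 For every path $\pi$, we have $\frb g_\pi+g_\pi\frb=\calH_\pi$ over $K_\pi$.
\end{lemma}

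\begin{proof}
 This holds for the first path, so assume it for $g=g_\pi$ and consider the step~\eqref{Eq:g}.
 Write $g=u\sigma v$ with $u,v\in\frb$ invertible and $\sigma$ a permutation matrix.
 Then $\sigma\in\calH_\pi$, so $\sigma_{ji'}=1$ for some $i'\neq i$.
 The matrices $\xi:=ue_{jj}u^{-1}$ and $\eta:=-v^{-1}e_{i'i'}v$ lie in $\frb$ and satisfy
 $\xi g+g\eta=0$ and $\xi_{jj}+\eta_{ii}=1$.
 With $g(t):=g+te_{ji}$, we obtain
 \[
    t^{-1}\bigl(\xi g(t)+g(t)\eta\bigr)\ =\ \xi e_{ji}+e_{ji}\eta\ \in\ e_{ji}+\calH_\pi\,.
 \]
 Thus the subspace $\frb g(t)+g(t)\frb$ of $\calH_{\pi'}$ contains matrices over $K_\pi[t]$ whose
 values at $t=0$ span $\calH_{\pi'}$.
 It therefore equals $\calH_{\pi'}$.
 The diagonal factor in~\eqref{Eq:g} does not affect this.
\end{proof}

\subsection{Lifts of a path}
Fix a puzzle, so that the edges of every path are labelled.

\begin{definition}\label{D:lift}
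 Let $R$ be a local $K_\pi$-algebra.
 A \emph{lift} of $\pi$ over $R$ is a ladder $N=(A\to B)$ over $R$ with the following properties.
 \begin{enumerate}
  \item[(a)] As a module with a basis, $N$ is a direct sum of \emph{blocks} $N(e)\otimes_kR$, one
     for each edge $e$ of $\pi$, where $N(e)$ is a model of the labelled edge $e$.
     The differential on each block is that of its model, plus maps into blocks further to the
     right.
  \item[(b)] The map $A_3\to B_3$ is $g_\pi$.
     (By (a), both tops are $R^n$, with bases indexed by the columns and by the rows.)
  \item[(c)] For each $c$, the complex $N_c$ is acyclic, $B_c$ has cohomology only in degree 0,
     and $H^0(B_c)$ maps isomorphically onto a direct summand $E_c$ of $B_3=R^n$ of rank $n_c$.
 \end{enumerate}
 We call $E=(E_c)$ the \emph{flag} of the lift.
\end{definition}

Over a local ring, a bounded complex of finite free modules is the direct sum of a contractible
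complex and one whose differential vanishes modulo the maximal ideal.
It follows that (c) may be checked over the residue field.
Also, (c) and the formation of $E$ are compatible with any change of the base ring.

A lift determines more than its flag.
There is a canonical isomorphism
\begin{equation}\label{Eq:det}
   \det H^0(B_c)\ \simeq\ \bigotimes_i(\det B_c^i)^{\otimes(-1)^i}\,,
\end{equation}
which is compatible, up to sign, with isomorphisms, base change, and short exact sequences of
complexes~\cite{KM}.
The basis of $B_c$ therefore gives a generator $\omega^B_c$ of the line
$\det E_c\subset\bigwedge^{n_c}R^n$.
As $N_c$ is acyclic, $A_c\to B_c$ is a quasi-isomorphism, so the basis of $A_c$ gives a second
generator $\omega^A_c$ of the same line.
These are the \emph{Pl\"ucker vectors} of the lift.
They are defined for any ladder satisfying (c), and we regard them as defined up to factors in
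$k^\times$.

\begin{lemma}\label{L:top}
 Suppose that the puzzle has boundary $(\lambda,\mu,\nu)$.
 Let $\pi$ be the last path, let $g=g_\pi$, and let $E$ be the flag of a lift of $\pi$ over $R$.
 Then $E$ is an $R$-point of $X^\circ_\lambda(gM)\cap X^\circ_\mu M$.
 The Pl\"ucker vectors of the lift depend only on $E$, $g$, $\lambda$, and $\mu$.
\end{lemma}

\begin{proof}
 The blocks filter $B$.
 A rising edge contributes a contractible level complex, and the $j$th falling edge contributes one
 that is homotopy equivalent over $k$ to $P_{\mu_j}$, with top spanned by $e_j$.
 Thus the graded pieces of $B_c$ have cohomology only in degree 0, and $E_c$ has a basis of vectors
 \[
    e_j+(\text{a combination of }e_{j+1},\dotsc,e_n)\,,\qquad\text{for the $j$ with }\mu_j\leq c\,.
 \]
 Hence $E\in X^\circ_\mu M$.
 The graded pieces and their bases are defined over $k$, so $\omega^B_c$ is the exterior product of
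 these vectors, up to $k^\times$.
 That is, $\omega^B_c$ is the generator of $\det E_c$ whose coordinate indexed by
 $\{j\mid\mu_j\leq c\}$ is 1.

 The image of $H^0(A_c)$ in $A_3$ is $g^{-1}E_c$.
 The same argument for $A$ shows that $g^{-1}E\in X^\circ_\lambda M$, and that the coordinate of
 $g^{-1}\omega^A_c$ indexed by $\{i\mid\lambda_i\leq c\}$ is 1.
\end{proof}

\subsection{Crossing the puzzle}\label{SS:crossing}
Let $\nu$ be the bottom word of the puzzle, let $E^\circ$ be a $K$-point of $X^\circ_\nu M$, and
let $\ell:=\dim X^\circ_\nu M$.
Suppose that $\psi=(\psi_1,\dotsc,\psi_\ell)$ are regular functions on an open neighborhood $U$ of
$E^\circ$ in the flag manifold over $K$, which vanish at $E^\circ$ and restrict to local coordinates
on $X^\circ_\nu M$ there.
In the application, $\psi=0$ will express the remaining Schubert conditions.

Let $z=(z_1,\dotsc,z_\ell)$ be variables.
A lift of $\pi$ over $K_\pi[[z]]$ is \emph{normalized} if its flag $E$ is a point of $U$ and
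$\psi(E)=z$.
Setting $z=0$ then gives a solution of $\psi=0$, and the dependence on $z$ records that this
solution is transverse.

\begin{lemma}\label{L:sweep}
 All the paths have normalized lifts, whose Pl\"ucker vectors at $z=0$ are related as follows.
 For the first path, they span the lines $\det E^\circ_c$.
 Crossing an upward triangle does not change them.
 Crossing a downward triangle whose rising edge has class $(\alpha,\beta)$ replaces $\omega^A_c$
 and $\omega^B_c$ by vectors of the form
 \begin{equation}\label{Eq:orders}
    t^{-\langle p_c,\alpha\rangle}\bigl(\omega^A_c+O(t)\bigr)
    \qquad\text{and}\qquad
    t^{-\langle p_c,\beta\rangle}\bigl(\omega^B_c+O(t)\bigr)\,.
 \end{equation}
\end{lemma}

The smallest case shows how~\eqref{Eq:orders} detects a label.

\begin{example}
 Take lines $E_0\subset k^2$ and $\nu=10$, so that $E_0^\circ=\langle e_2\rangle$ and $\ell=0$.
 There is one downward triangle, and the last matrix is
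 \[
    g\ =\ \begin{pmatrix}1&1\\0&t^{-1}\end{pmatrix}.
 \]
 In the puzzle with $(\lambda,\mu)=(10,01)$, the rising edge of the downward triangle has label $10$
 and class $(p_0,p_0-p_1)$.
 By Lemma~\ref{L:top}, the solution is $E_0=gM^1$, and
 $\omega^A_0=\omega^B_0=t^{-1}(e_2+te_1)$.
 In the puzzle with $(\lambda,\mu)=(01,10)$, that edge has label $0$ and class $(p_0,0)$.
 Now $E_0=M^1$, with $\omega^A_0=-t^{-1}e_2$ and $\omega^B_0=e_2$.\hfill$\diamond$
\end{example}

\begin{proof}[Proof of Lemma~\ref{L:sweep}]
 The formal neighborhood of $E^\circ$ in $X^\circ_\nu M$ is a $K[[z]]$-point $E$ with $\psi(E)=z$.
 We have $E=uE^\nu$, where $u$ is lower unitriangular over $K[[z]]$ and
 $E^\nu_c=\langle e_j\mid\nu_j\leq c\rangle$.
 The direct sum of the ladders $\nu_j^0$ is a lift of the first path with flag $E^\nu$.
 Conjugate its differential by the automorphism that acts as $u$ on $A_3$ and on $B_3$ and fixes the
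 basis vectors of lower level.
 The result is a normalized lift.

 Now let $N$ be a normalized lift of $\pi$ over $R=K_\pi[[z]]$, and let $\pi'$ be the next path.

 \smallskip\noindent\emph{Upward triangles.}
 Let $h$ be the model in the block of the horizontal edge being replaced.
 By Lemma~\ref{L:models}, $h$ is homotopy equivalent to a model $h'=f\oplus m$ with differential
 $\partial_f+\partial_m+\theta$, where $f$ and $m$ are models of the two new edges.
 The minimal summands of $h$ and $h'$ are isomorphic.
 Their contractible summands have zero top, because $A_3$ and $B_3$ have zero differential in any
 model.
 Hence there is an isomorphism of ladders $h\oplus S\simeq h'\oplus S'$ over $k$, where $S$ and $S'$
 are contractible with zero top.
 It acts by the same scalar on the two top vectors, and we scale it to make that scalar 1.

 Add $S\otimes R$ to $N$, apply this isomorphism, and divide the resulting block into $f\oplus S'$
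 followed by $m$.
 This is a lift of $\pi'$ with the same flag.
 Its Pl\"ucker vectors have changed only by factors in $k^\times$.

 \smallskip\noindent\emph{Downward triangles.}
 The path $\pi$ has the form~\eqref{Eq:path}.
 We write $f'$, $m$, and $f$ also for the models on those edges.
 The component of the differential from $m$ to the adjacent block $f$ is a cocycle.
 Since $\Hom^1(m,f)=0$, it equals $\partial_f\kappa-\kappa\partial_m$ for a map
 $\kappa\colon m\otimes R\to f\otimes R$ of degree 0.
 Conjugating by $1+\kappa$ removes this component.
 This automorphism is unipotent and induces the identity on $A_3$ and $B_3$, so it preserves the flag,
 the matrix $g_\pi$, and the Pl\"ucker vectors.
 We may therefore assume that the component is zero.

 Merge these two blocks into one block $W:=m\oplus f$.
 Deform it over $R[[s]]$ by giving it the differential $\partial_m+\partial_f+s\theta$, with $\theta$
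 as in Lemma~\ref{L:models}(2).
 We extend this to a deformation of $N$, adjust its top, and then normalize it.

 \smallskip\noindent\emph{Step 1: Extending the deformation.}
 We use the following observation.
 Let $X$ and $Y$ be ladders over $R[[s]]$ whose reductions to the residue field $K_\pi$ have
 $\Hom^2=0$.
 Then every cocycle $X/sX\to Y/sY$ of degree 1 lifts to a cocycle $X\to Y$.
 Indeed, the complex of maps from $X$ to $Y$ is the sum of a contractible complex and a complex that
 is zero in degree 2, and cocycles of degree 1 lift in both.
 Thus deformations of a subcomplex and of its quotient can be glued whenever this $\Hom^2$ vanishes.

 Let $Q$ be the quotient of $N$ formed by the first run of rising edges in~\eqref{Eq:path}, and let
 $Y$ be the kernel of $N\to Q$.
 Let $C\subset Y$ be the subcomplex formed by the last run of falling edges, and put $Z:=Y/C$.
 The edges of $Q$ and $C$ lie on the boundary of the puzzle, so they carry digits.

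 First deform $Z$, attaching its blocks one at a time from right to left, and keeping every diagonal
 block other than $W$ constant.
 It suffices that $\Hom^2$ vanish from the model of each edge of $Z$ to the model of each edge in a
 later block.
 Since $m$ and $f$ now lie in the same block, Lemma~\ref{L:models}(1) covers every pair except
 $(f',m)$.
 These two are edges of one piece, so Lemma~\ref{L:models}(2) covers that pair.

 Next attach the constant deformation of $C$, and then that of $Q$.
 We must show that $\Hom^2(Z,C)$ and $\Hom^2(Q,Y)$ vanish over the residue field, and we work over
 that field for the rest of this paragraph.
 By (c), the level complex $|N|$ is contractible.
 Up to homotopy, $|C|$ is filtered by complexes $P_a$ and $|Q|$ by complexes $P_a[1]$.
 By~\eqref{Eq:P}, the outer terms of the exact sequence
 \[
   \Hom^1(|C|,P_c)\ \longrightarrow\ \Hom^2(|Z|,P_c)\ \longrightarrow\
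   \Hom^2(|Y|,P_c)\simeq\Hom^3(|Q|,P_c)
 \]
 vanish.
 By~\eqref{Eq:digits}, $\Hom^2(Z,c^-)=0$ for every digit $c$, and so $\Hom^2(Z,C)=0$.
 Similarly,
 \[
    \Hom^2(c^+,Y)\ =\ H^1(Y_c)\ \simeq\ H^0(Q_c)\ =\ 0\,,
 \]
 as $Q_c$ has cohomology only in degree $-1$.
 Hence $\Hom^2(Q,Y)=0$.

 We obtain a block triangular ladder $\widetilde N$ over $R[[s]]$ that reduces to $N$ modulo $s$.
 It satisfies (c), since that condition may be checked over the residue field.

 \smallskip\noindent\emph{Step 2: Adjusting the top.}
 Let $(j,i)$ be the entry of the new horizontal edge.
 The top $\widetilde g$ of $\widetilde N$ lies in $\calH_{\pi'}$ and reduces to $g_\pi$ modulo $s$.
 Its $(j,i)$ entry is $s$, and its entries at the other horizontal edges are 1.
 By Lemma~\ref{L:open}, $\calH_{\pi'}$ is spanned over $K_\pi$ by $\frb g_\pi$, $g_\pi\frb$, and
 $e_{ji}$.
 Solving modulo successive powers of $s$, we may write
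 \[
    \widetilde g\ =\ u\,(g_\pi+te_{ji})\,v\,,
 \]
 where $t\in sR[[s]]$, and $u,v$ are lower triangular over $R[[s]]$ and congruent to the identity
 modulo $s$.
 By~\eqref{Eq:corner}, $s=u_{jj}tv_{ii}$.
 Thus $R[[s]]=R[[t]]$, and we identify $t$ with the variable in~\eqref{Eq:g}.
 Also by~\eqref{Eq:corner}, $u_{j'j'}v_{i'i'}=1$ for the entry $(j',i')$ of every other horizontal
 edge.

 Let $\Gamma$ act as $v$ on the basis vectors of $A$ of level 3 and as $u^{-1}$ on those of $B$.
 For each edge of $\pi$, the diagonal entries of $\Gamma$ at its one or two top vectors agree.
 Let $\Gamma$ multiply the other basis vectors for that edge by this common entry.
 Then $\Gamma$ is block triangular, is a scalar on the diagonal block of each edge of $\pi$, has no
 component between $m$ and $f$, and is the identity modulo $t$.
 Conjugate the differential of $\widetilde N$ by $\Gamma$.
 The top becomes $g_\pi+te_{ji}$, the differential of $W$ becomes $\partial_m+\partial_f+t\theta$, and
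 the other diagonal blocks do not change.

 \smallskip\noindent\emph{Step 3: Normalizing.}
 The flag $\widetilde E$ of $\widetilde N$ is a $K_\pi[[z,t]]$-point of $U$, and
 $\psi(\widetilde E)\equiv z$ modulo $t$.
 Hence $z\mapsto\psi(\widetilde E)$ defines an automorphism of $K_\pi[[z,t]]$ that fixes $K_\pi[[t]]$
 and is the identity modulo $t$.
 Apply its inverse to the entries of the differential.
 This preserves the properties obtained above, and now $\psi(\widetilde E)=z$.
 As $\widetilde N$ still reduces to $N$, its Pl\"ucker vectors are those of $N$ modulo $t$.

 Finally, extend scalars to $K_\pi((t))[[z]]$ and multiply each basis vector of $f$ by $t^{-1}$.
 The differential of $W$ becomes $\partial_m+\partial_f+\theta$, so $W$ is a model of the new
 horizontal edge.
 The top becomes $g_{\pi'}$.
 The flag is unchanged, because $f$ contributes nothing to $B_3$.
 We have a normalized lift of $\pi'$.
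 The contributions of $f$ to $A_c$ and $B_c$ have Euler characteristics $\langle p_c,\alpha\rangle$
 and $\langle p_c,\beta\rangle$, by~\eqref{Eq:P}.
 By~\eqref{Eq:det}, the rescaling multiplies the Pl\"ucker vectors by the powers of $t$
 in~\eqref{Eq:orders}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Real solutions to Schubert problems}\label{S:real}

A \emph{transverse solution} of~\eqref{Eq:instance} is a point that lies in all the cells
$X^\circ_{\lambda^i}F_i$ and at which these cells meet transversally.
We first find the expected number of transverse solutions over a field of Laurent series, and then
pass to the real numbers.

\subsection{Solutions over Laurent series}

\begin{theorem}\label{T:Laurent}
 Let $k$ be a field, let $n,r\geq1$, and put $q:=(r-1)\binom n2$.
 There are complete flags $F_1,\dotsc,F_r$ over $L:=k((t_1))\dotsb((t_q))$ with the following
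 property.
 For every flag manifold in $L^n$ with at most three steps and every Schubert problem
 $\blam=(\lambda^1,\dotsc,\lambda^r)$ on it, the intersection~\eqref{Eq:instance} has at least
 $\deg\blam$ transverse solutions that are rational over $L$.
\end{theorem}

\begin{proof}
 When $r=1$, the Schubert variety is a rational point.
 Suppose that flags $G_1,\dotsc,G_r$ over a field $K$ have the stated property.
 Choose coordinates in which $G_1=M$.
 Let $\pi$ be the last path of Section~\ref{S:lifts}, and put $L:=K_\pi$ and $g:=g_\pi$.
 This adjoins $\binom n2$ variables, one for each downward triangle.
 We show that the flags
 \begin{equation}\label{Eq:newflags}
     gM,\ M,\ G_2,\ \dotsc,\ G_r
 \end{equation}
 have the stated property over $L$.

 Let $\blam=(\lambda,\mu,\lambda^2,\dotsc,\lambda^r)$ be a Schubert problem.
 Consider the pairs $(\mathcal P,E^\circ)$, where $\mathcal P$ is one of the puzzles counted by some
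 $c^\nu_{\lambda,\mu}$, and $E^\circ$ is a $K$-rational transverse solution of the problem
 $(\nu,\lambda^2,\dotsc,\lambda^r)$ for the flags $M,G_2,\dotsc,G_r$.
 By Theorem~\ref{T:puzzle} and the induction hypothesis, the number of pairs is at least
 \[
    \sum_\nu c^\nu_{\lambda,\mu}\,\deg(\nu,\lambda^2,\dotsc,\lambda^r)\ =\ \deg\blam\,.
 \]
 We construct a transverse solution from each pair, and then show that it determines the pair.

 Let $\Omega$ be the intersection of the cells $X^\circ_{\lambda^i}G_i$ for $i\geq2$, which is the
 whole flag manifold if $r=1$.
 On a small enough neighborhood $U$ of $E^\circ$, these cells meet transversally, and $\Omega$ is
 defined by $\ell=\dim X^\circ_\nu M$ functions $\psi$.
 These restrict to local coordinates on $X^\circ_\nu M$ at $E^\circ$, as required in
 Subsection~\ref{SS:crossing}.
 Lemmas~\ref{L:sweep} and~\ref{L:top} give an $L[[z]]$-point $E(z)$ of
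 \begin{equation}\label{Eq:Richardson}
    X^\circ_\lambda(gM)\ \cap\ X^\circ_\mu M\ \cap\ U
 \end{equation}
 with $\psi(E(z))=z$.
 Then $E:=E(0)$ is an $L$-rational solution for the flags~\eqref{Eq:newflags}.
 By Lemma~\ref{L:open}, $\frb+g\frb g^{-1}$ consists of all matrices, so the two cells
 in~\eqref{Eq:Richardson} meet transversally.
 The equation $\psi(E(z))=z$ shows that $d\psi$ has rank $\ell$ on the tangent space
 to~\eqref{Eq:Richardson} at $E$.
 Thus $E$ is a transverse solution.

 By Lemma~\ref{L:top}, $E$ determines the Pl\"ucker vectors at $z=0$ of the last lift, up to
 $k^\times$.
 Take the order and the leading coefficient of each vector with respect to the variable adjoined
 last.
 By~\eqref{Eq:orders}, the orders give the numbers $\langle p_c,\alpha\rangle$ and
 $\langle p_c,\beta\rangle$ for $c=0,\dotsc,3$.
 These determine the class $(\alpha,\beta)$ of the rising edge of the last downward triangle.
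 The leading coefficients are the Pl\"ucker vectors before that triangle was crossed.
 Repeating this for each variable in turn, we recover the class of the rising edge of every downward
 triangle.
 At the end we recover the lines $\det E^\circ_c$, and hence $E^\circ$ and $\nu$.

 The remaining rising edges of $\mathcal P$ lie on its left side, so we know the classes of all rising
 edges and of the bottom edges.
 The first equation of~\eqref{Eq:good} now determines the classes of all edges, one row at a time.
 Distinct labels have distinct classes, so $E$ determines $\mathcal P$.
\end{proof}

\subsection{Real flags}

\begin{theorem}\label{T:real}
 For any $n$ and $r$, there is a nonempty Euclidean open set of $r$-tuples $(F_1,\dotsc,F_r)$ of real
 complete flags in $\C^n$ with the following property.
 For every flag manifold in $\C^n$ with at most three steps and every Schubert problem
 $(\lambda^1,\dotsc,\lambda^r)$ on it, the intersection
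 \[
   X_{\lambda^1}F_1\ \cap\ \dotsb\ \cap\ X_{\lambda^r}F_r
 \]
 is transverse and all of its points are real.
\end{theorem}

\begin{proof}
 There are finitely many Schubert problems $\blam$ to consider.
 The existence of $r$ flags for which each has $\deg\blam$ distinct transverse solutions is therefore
 an existential sentence in the language of fields.
 By Theorem~\ref{T:Laurent}, it holds in $\R((t_1))\dotsb((t_q))$.
 That field can be ordered, so the sentence holds in a real closed field, and by Tarski's transfer
 principle it holds in $\R$.

 By the implicit function theorem, these real transverse solutions persist on a Euclidean open set of
 tuples of real flags.
 That set is Zariski dense.
 It thus has a nonempty open subset on which every intersection~\eqref{Eq:instance} is transverse and
 has exactly $\deg\blam$ complex points.
 There, the real solutions account for all the points.
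\end{proof}

Two-step flag manifolds govern the quantum cohomology of Grassmannians, which gives a statement about
curves.

\begin{corollary}
 For each $n$ there are three real flags in $\C^n$ with the following property.
 Let $X_1,X_2,X_3$ be Schubert varieties in $\Gr(a,n)$, one for each flag, whose codimensions add up
 to $a(n-a)+\delta n$.
 Then every map $\mathbb P^1\to\Gr(a,n)$ of degree $\delta$ that sends $0$, $1$, and $\infty$ into
 $X_1$, $X_2$, and $X_3$ is defined over $\R$.
\end{corollary}

\begin{proof}
 Buch, Kresch, and Tamvakis~\cite{BKT} showed that for general flags, taking the kernel and the span
 of a map is a bijection from these maps to the solutions of a Schubert problem, for the same three
 flags, on the manifold of flags with dimensions $a-\delta$ and $a+\delta$.
 (There are no such maps when $\delta>\min\{a,n-a\}$.)
 For real flags, this bijection commutes with complex conjugation.
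 Choose general flags in the open set of Theorem~\ref{T:real}.
\end{proof}

\begin{remark}
 The restriction to three steps is used twice: in the count of Theorem~\ref{T:puzzle}, and in the
 properties (T1)--(T3).
 With $d$ steps, ladders are complexes over $k\mathsf A_2\otimes k\mathsf A_{d+1}$.
 This algebra has derived type $\mathsf D_4$, $\mathsf E_6$, or $\mathsf E_8$ for $d=1,2,3$, and it is
 not of Dynkin type for larger $d$.
 Our argument does not decide whether every Schubert problem with four or more steps has an instance
 with only real solutions.\hfill$\diamond$
\end{remark}

\end{document}
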